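# Instability of Stratified Steady Periodic Water Waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stability of periodic traveling waves in a continuously stratified ideal fluid. In a channel with any real-analytic stable stratification and current, we prove that every wave without stagnation whose streamlines have one crest per period is unstable, whatever its amplitude. The linearized Euler equations have exponentially growing three-dimensional modes, and the wave is nonlinearly unstable in the energy norm. We also construct growing modes for waves beneath a free surface.

## 1. Introduction

A stratified fluid supports periodic waves of permanent form, from infinitesimal ones to waves on the verge of stagnation. Whether they can persist is another matter. Experiments and formal calculations going back to the 1960s suggest that an internal wave always loses energy to shorter waves. In this paper we prove instability for the full Euler equations, with no restriction on the amplitude.

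Let $x$ be the direction of propagation, $y$ the vertical, and $z$ the direction along the crests. The velocity $\mathbf u$, density $\varrho$ and pressure $\mathcal P$ satisfy
$$\varrho(\mathbf u_t+\mathbf u\cdot\nabla \mathbf u)+\nabla\mathcal P=-g\varrho e_y,\qquad \varrho_t+\mathbf u\cdot\nabla\varrho=0,\qquad \nabla\cdot\mathbf u=0. \tag{1.1}$$
The bed $y=0$ is impermeable. The upper boundary $S$ is either a flat rigid lid, in which case we speak of a *channel*, or a free surface at constant pressure.

We work in the frame of the wave. A *steady wave* is a solution $(U,\rho,P)$ that is smooth up to the boundary, independent of $t$ and $z$, and $L$-periodic in $x$, with $U=(U_1,U_2,0)$, $U_2\not\equiv0$, and
$$U_1>0,\qquad \rho>0,\qquad \rho_y<0 \tag{1.2}$$
in the closed fluid domain. Up to a reflection in $x$, the first inequality is the no-stagnation condition $u<c$ of [22]. The last says that the stratification is stable. We write $N=(-g\rho_y/\rho)^{1/2}$ for the buoyancy frequency, $q=|U|$ for the speed, and $\psi$ for the stream function, so that $(U_1,U_2)=(\psi_y,-\psi_x)$.

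Our only assumption on the shape of the wave concerns the bed.

**(M)** The function $q(\cdot,0)$ is not constant, and there are $x_1<x_2<x_1+L$ such that it is monotone on $[x_1,x_2]$ and on $[x_2,x_1+L]$.

The linearized equations for perturbations $(v,r,p)$ of $(U,\rho,P)$ are
$$\rho(v_t+U\cdot\nabla v+v\cdot\nabla U)-\frac r\rho\nabla P+\nabla p=0,\qquad r_t+U\cdot\nabla r+v\cdot\nabla\rho=0,\qquad\nabla\cdot v=0, \tag{1.3}$$
with $v_2=0$ on solid walls. On a free surface with normal displacement $h/q$, the conditions are
$$h_t+U\cdot\nabla h=v\cdot\nabla\psi,\qquad p=bh,\qquad b:=-q^{-2}\nabla P\cdot\nabla\psi. \tag{1.4}$$
A *growing mode* is a smooth solution with $v\not\equiv0$ that is $2L$-periodic in $x$ and depends on $(t,z)$ through a factor $e^{\lambda t+ilz}$ with $\operatorname{Re}\lambda>0$.

Our main result is the following.

**Theorem 1.1.** *Consider any steady wave in a channel that satisfies (M) and is real-analytic in the interior of the fluid. There is $\gamma_*>0$ with the following properties.*

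*(i) For every $\varepsilon>0$ and every sufficiently large $l$, there is a growing mode with $\operatorname{Re}\lambda>\gamma_*-\varepsilon$ and $|\operatorname{Im}\lambda|<\varepsilon$.*

*(ii) Fix such a mode. There is $\varepsilon_0>0$ such that, for all small $\delta>0$, system (1.1) has a smooth solution on $[0,T_\delta]$, with period $2L$ in $x$ and $2\pi/l$ in $z$, satisfying*
$$\|(\mathbf u-U,\varrho-\rho)(0)\|_{H^s}\le C_s\delta\quad\text{for every }s,\qquad \inf_V\|\mathbf u(T_\delta)-V\|_{L^2}\ge\varepsilon_0 .$$
*Here $T_\delta=(\operatorname{Re}\lambda)^{-1}\log(1/\delta)+O(1)$, and the infimum is over all vector fields $V$ independent of $z$.*

Thus the solution leaves a fixed neighborhood of the wave, of its translates, and of every other two-dimensional flow.

To include a free surface, call a wave *internal* if some connected component of $\{U_2\neq0\}$ does not meet $S$. Every wave in a channel is internal. Beneath a free surface, this includes the small waves of every mode other than the surface mode.

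**Theorem 1.2.** *Consider a steady wave satisfying (M). If $S$ is free, assume the Rayleigh–Taylor condition $b>0$. Suppose that either*

*(a) the wave is internal and real-analytic in the interior, or*

*(b) $\int_0^L (N/q)(x,0)\,dx>\pi$.*

*Then conclusion (i) of Theorem 1.1 holds. In a channel, (ii) holds as well.*

Some comments on the hypotheses are in order. The pseudo-stream function of a steady wave solves Yih's semilinear elliptic equation [22, §2]. The wave is therefore analytic in the interior whenever its streamline density and Bernoulli functions are analytic.

Differentiating Yih's equation in $x$ shows that $\sqrt\rho\,U_2$ solves a linear elliptic equation. If the wave is symmetric and $U_2$ has one sign for $0<x<L/2$, Hopf's lemma gives $\partial_xU_1=-\partial_yU_2\ne0$ on that part of the bed, and (M) follows. This is the nodal pattern preserved by the global bifurcation theory of [22].

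For a small wave, (b) says that the frequency seen by particles on the bed is less than $2N$. It applies to surface waves too, and requires no analyticity.

We turn to earlier work. Periodic stratified waves were first constructed by Dubreil-Jacotin [11]. Finite-amplitude waves in a channel were studied by Turner [20], Bona, Bose and Turner [7] and Amick [2]. Walsh [22] obtained global continua with a free surface. These are existence theories, and they leave stability open.

The resonant instability of small internal waves was identified by Davis and Acrivos [9] and Hasselmann [14]. Mied [17] and Drazin [10] treated plane waves in an unbounded, uniformly stratified Boussinesq fluid by formal and numerical Floquet analysis. See [1] for modes in a channel. The closest rigorous results concern the two-dimensional Boussinesq equations. Bianchini, Maspero and Pasquali [6] prove spectral instability of small plane waves, and Bianchini, Franzoi and Maspero [5] address nonlinear instability.

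At finite amplitude, the short-wave method of Friedlander and Vishik [12] and Lifschitz and Hameiri [16] gives a sufficient condition for growth in terms of an ODE along particle paths. It has been applied to explicit waves, for example in [15, 19]. Bayly [4] used it to construct modes of large spanwise wavenumber asymptotically. For our waves there are two obstacles. No formula is available with which to test the condition, and the condition by itself does not produce eigenvalues.

We begin in §2 by passing to streamline coordinates and recasting the eigenvalue problem in Fredholm form. In §3 we show that the short-wave ODE, a Hill equation, is always unstable on some streamline. Translation invariance forces a resonance, and analytic continuation across the streamlines shows that the corresponding gap cannot be closed. The last step uses the classical argument behind four-vertex theorems (cf. [18]).

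In §4 we obtain eigenvalues from a Szegő-type limit for determinants, using a potential-theoretic argument in the spirit of Widom [23]. In §5 we pass to the nonlinear equations by Grenier's method [13]. The main theorems are proved in §6.

## 2. Reformulation of the Problem

Choose the unit of time so that $\psi=0$ on the bed and $\psi=\pi$ on $S$. The density is a function $\rho(\psi)$ with $\rho'<0$. Put $\nu=\nabla\psi/q$ and $\omega=\Delta\psi$, and define the curvature $\kappa$ of the streamlines by $(U\cdot\nabla U)\cdot\nu=\kappa q^2$. A dot denotes $U\cdot\nabla$. The steady equations give
$$U\cdot\nabla U=\tfrac12\nabla q^2-\omega\nabla\psi=-\frac{\nabla P}\rho-ge_y,\qquad \dot\omega=\frac{\rho'}{\rho^2}\dot P,\qquad \omega=\partial_\nu q-\kappa q. \tag{2.1}$$
The second identity is the curl of the first. Define
$$Q:=\frac1q\Big(\frac{\rho'}{\rho^2}\partial_\nu P-2\kappa\omega\Big).$$
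By (1.2) and (2.1),
$$Q=-\frac{g\rho'\nu_2}{\rho q}>0\qquad\text{wherever }\kappa=0. \tag{2.2}$$
Every periodic graph has a point where $\kappa=0$, so $Q$ does not vanish identically on any streamline. On the bed, $Q=N^2/q^2$ is a positive constant times $1/q$.

Let $\tau$ be the travel time along a streamline from $x=0$, and let $T(\psi)$ be the time needed to cross one wavelength. Put $\Omega=\pi/T$ and $\theta=\Omega\tau$. Let $\mathcal O$ be the fluid domain with $x$ taken modulo $2L$. In the coordinates $(\theta,\psi)$ it is $(\mathbb R/2\pi\mathbb Z)\times(0,\pi)$, and
$$dx\,dy=d\tau\,d\psi=\Omega^{-1}d\theta\,d\psi,\qquad \mathcal D:=\lambda+U\cdot\nabla=\lambda+\Omega(\psi)\partial_\theta .$$
For $\operatorname{Re}\lambda>0$, the inverse $\mathcal D^{-1}$ multiplies the $n$th Fourier coefficient in $\theta$ by $(\lambda+in\Omega(\psi))^{-1}$. Hence $\mathcal D^{-1}$ and $\partial_\theta\mathcal D^{-1}$ are bounded on every $H^s(\mathcal O)$ and holomorphic in $\lambda$. On $L^2$ we have $\|\mathcal D^{-1}\|\le1/\operatorname{Re}\lambda$.

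Write $\nabla_l=(\partial_x,\partial_y,il)$. For a growing mode, $r=-\rho'w$ and $h=w|_S$, where $w=\mathcal D^{-1}(v\cdot\nabla\psi)$. The remaining equation is
$$\mathcal Dv+v\cdot\nabla U+\frac{\rho'}{\rho^2}w\nabla P=F,\qquad F=-\rho^{-1}\nabla_lp. \tag{2.3}$$

**Lemma 2.1** (Components). *Let $\lambda\in\mathbb C$ and let $F$ be any vector field along a streamline. Suppose $\mathcal Dw=v\cdot\nabla\psi$, and put $e=v\cdot U+\omega w$. Then the first equation in (2.3) is equivalent to*
$$\mathcal De=F\cdot U,\qquad \mathcal D(q^{-2}\mathcal Dw)+Qw=q^{-2}F\cdot\nabla\psi-\frac{2\kappa}qe,\qquad \mathcal Dv_3=F_3 .$$

*Proof.* We take components along $U$, $\nabla\psi$ and $e_z$. By (2.1), the first is $\mathcal D(v\cdot U)=F\cdot U-\omega\mathcal Dw-\dot\omega w$.

For the second, differentiating $U\cdot\nabla\psi=0$ gives $v\cdot(U\cdot\nabla)\nabla\psi=-(v\cdot\nabla U)\cdot\nabla\psi$. Splitting $v$ into tangential and normal parts and using $\nabla\cdot U=0$ gives
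$$(v\cdot\nabla U)\cdot\nabla\psi=-(\dot q/q)\mathcal Dw+\kappa q\,v\cdot U .$$
Therefore
$$\mathcal D^2w=F\cdot\nabla\psi+2(\dot q/q)\mathcal Dw-2\kappa q\,v\cdot U-\rho'\rho^{-2}q\,(\partial_\nu P)w .$$
Divide by $q^2$. The third component is immediate. ∎

We next eliminate the pressure. For a vector field $m$, let $\mathcal Mm=\mathcal Dm+\sum_jm_j\nabla U_j$. Then $\mathcal M\nabla_l\varphi=\nabla_l\mathcal D\varphi$, and
$$\mathcal M(f\nabla\psi)=(\mathcal Df)\nabla\psi,\qquad \mathcal M(f\nabla\theta)=(\mathcal Df)\nabla\theta+\Omega'f\nabla\psi,\qquad\mathcal M(fe_z)=(\mathcal Df)e_z .$$
So $\mathcal M$ is invertible for $\operatorname{Re}\lambda>0$, and its inverse is built from $\mathcal D^{-1}$ and smooth multipliers.

Let $\mathcal H=L^2(\mathcal O;\mathbb C^3)$ with the measure $\rho\,dx\,dy$. Scalar functions are measured in $L^2(d\theta\,d\psi)$. Define
$$\Gamma v=\Omega^{-1}v\cdot\nabla\psi,\qquad \Gamma^*f=\rho^{-1}f\nabla\psi,\qquad Av=-\mathcal D^{-1}\big(\rho\omega\Omega^{-1}v\cdot\nabla\theta\big),$$
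$$Bf=\rho^{-1}\mathcal M^{-1}\Big(\rho\omega f\nabla\theta+\frac{\rho'\Omega}\rho(\mathcal D^{-1}f)\nabla P\Big),\qquad Z=B\Gamma+\Gamma^*A .$$
These operators do not depend on $l$, and they act on each streamline separately. With $\langle\partial_\theta\rangle=(1-\partial_\theta^2)^{1/2}$, both $\langle\partial_\theta\rangle A$ and $B\langle\partial_\theta\rangle$ are bounded, locally uniformly in $\operatorname{Re}\lambda>0$. There is also a $\lambda_1$ such that $\|Z\|\le\frac12$ for $\operatorname{Re}\lambda\ge\lambda_1$.

Since
$$v\cdot\nabla U-\sum_jv_j\nabla U_j=\omega\,(v_2,-v_1,0)=\omega\Omega^{-1}\big((v\cdot\nabla\psi)\nabla\theta-(v\cdot\nabla\theta)\nabla\psi\big),$$
the first equation in (2.3) reads
$$\mathcal M\big(\rho(v+Zv)\big)=\rho F. \tag{2.4}$$

Let $\mathcal H_l\subset\mathcal H$ be the orthogonal complement of the fields $\rho^{-1}\nabla_l\varphi$ with $\varphi\in H^1(\mathcal O)$. If $S$ is free, we use only those $\varphi$ that vanish on $S$. Elements of $\mathcal H_l$ are divergence free and tangent to the solid walls. In our coordinates they satisfy
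$$\partial_\psi(\Gamma v)+\partial_\theta(\Omega^{-1}v\cdot\nabla\theta)+il\Omega^{-1}v_3=0. \tag{2.5}$$
Let $\mathbb P_l$ be the orthogonal projection onto $\mathcal H_l$, and set
$$K_l(\lambda)=\mathbb P_lZ\mathbb P_l .$$

**Lemma 2.2** (Smoothing). *For $l\in\mathbb R$, $\operatorname{Re}\lambda>0$ and every integer $s\ge0$, $K_l$ maps $H^s\cap\mathcal H_l$ boundedly into $H^{s+1}$. In a channel, there is a growing mode with parameters $(\lambda,l)$ if and only if $I+K_l(\lambda)$ has a kernel.*

*Proof.* Let $v\in H^s\cap\mathcal H_l$. By (2.5), $\partial_\psi\Gamma v\in H^s+\partial_\theta H^s$. Hence $\mathcal D^{-1}(a\Gamma v)\in H^{s+1}$ for every smooth $a$, and so $B\Gamma v\in H^{s+1}$. By elliptic regularity, $\mathbb P_l$ preserves $H^{s+1}$.

Next, $f=Av$ satisfies $f,\partial_\theta f\in H^s$. The field $\tilde v=\mathbb P_l\Gamma^*f$ is divergence free, and
$$\nabla_l\times(\rho\tilde v)=\nabla_lf\times\nabla\psi\in H^s,$$
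because no $\psi$-derivative of $f$ occurs. The normal component of $\tilde v$ vanishes on solid walls, and its tangential components vanish on a free surface. The div–curl estimate gives $\tilde v\in H^{s+1}$.

In a channel, an element $v$ of the kernel is therefore smooth and satisfies $\rho(v+Zv)=-\nabla_l\varphi$ for some smooth $\varphi$. This is (2.4) with $p=\mathcal D\varphi$. The converse follows by reversing these steps. ∎

## 3. Parametric Resonance

We shall see in §4 that perturbations oscillating like $e^{il(\xi\psi+z)}$, with $l$ large, are governed by Hill's equation
$$\frac d{d\tau}\Big((q^{-2}+\sigma)\frac{dw}{d\tau}\Big)+Qw=0 \tag{3.1}$$
on each streamline, with $\sigma=\xi^2$. Let $M(\psi,\sigma)$ be its monodromy matrix over $[0,T]$, acting on $(w,(q^{-2}+\sigma)\dot w)$. We call (3.1) *hyperbolic* if $|\operatorname{tr}M|>2$. The aim of this section is the following theorem.

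**Theorem 3.1** (Hyperbolicity). *Assume (M), and either (a) or (b) of Theorem 1.2. Then (3.1) is hyperbolic for some $\psi$ and some $\sigma\ge0$.*

### 3.1. Overview

Only $\sigma\ge0$ has physical meaning, but we need the whole range
$$\sigma>\sigma_*(\psi):=-\min_\tau q^{-2}.$$
Let $\mu_1\le\mu_2<\mu_3$ be the lowest eigenvalues of the form
$$\mathfrak q_\sigma[w]=\int_0^T\big((q^{-2}+\sigma)\dot w^2-Qw^2\big)\,d\tau$$
on $T$-antiperiodic functions. They are continuous in $(\psi,\sigma)$. Moreover, $\mu_1$ is strictly increasing in $\sigma$ and tends to $+\infty$. We use the following facts from Floquet theory [8, Chap. 8, §3].

- If $\mu_1<0<\mu_2$, or if $\mathfrak q_\sigma$ is positive definite on $T$-periodic functions, then (3.1) is hyperbolic.
- Zero is a double antiperiodic eigenvalue exactly when $M=-I$.
- If $\mu_1=\mu_2=0$, every nontrivial solution has exactly one zero per period.

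In particular:
$$\text{if }\sigma>0\text{ and }\mu_1=0<\mu_2,\text{ then (3.1) is hyperbolic for slightly smaller }\sigma. \tag{3.2}$$

We first show that $\mu_1$ vanishes at some positive $\sigma$. The difficulty is that $\mu_2$ might vanish at the same point. We can exclude this on the bed, although the relevant value of $\sigma$ there may be negative. Analytic continuation links the two facts.

### 3.2. Existence of a resonance

**Lemma 3.2** (Resonance).

*(i) If the wave is internal, then $\mu_1(\psi,0)<0$ for some $\psi$.*

*(ii) If $Q>0$ on a streamline and $\Theta:=\int_0^Tq\sqrt Q\,d\tau>\pi$, then $\mu_1(\psi,0)<0$ there.*

*Proof.* (i) Differentiate the steady equations in $x$. This shows that (2.3) holds with
$$\lambda=0,\qquad v=U_x,\qquad w=-\psi_x=U_2,\qquad p=P_x .$$
By (2.1), $e=(U\cdot\nabla U)_1=-P_x/\rho$. Lemma 2.1 therefore gives
$$\rho\big((q^{-2}\dot w)^{\textstyle\cdot}+Qw\big)=-q^{-2}\nabla P_x\cdot\nabla\psi+\frac{2\kappa}qP_x .$$
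Let $G$ be a component of $\{U_2\ne0\}$, taken modulo $L$ in $x$, that does not meet $S$. The function $\chi=w\mathbf 1_G$ is Lipschitz and vanishes on both boundaries. Multiply by $\chi$ and integrate over one period. By (2.1), $\nabla\cdot(q^{-2}\nabla\psi)+2\kappa/q=-\omega/q^2$, so
$$\iint\rho\,(Q\chi^2-q^{-2}\dot\chi^2)\,dx\,dy=\iint_G\frac{P_x}{q^2}\,(\nabla w\cdot\nabla\psi-\omega w)\,dx\,dy .$$
Here $\nabla w\cdot\nabla\psi=-U_x\cdot U$, so the bracket on the right equals $-e=P_x/\rho$. We obtain
$$\int_0^\pi\rho\,\mathfrak q_0[\chi(\cdot,\psi)]\,d\psi=-\iint_G\frac{P_x^2}{\rho q^2}\,dx\,dy\le0. \tag{3.3}$$
Hence there is a streamline on which $\chi\not\equiv0$ and $\mathfrak q_0[\chi]\le0$.

On that streamline $\int_0^TU_2\,d\tau=0$, whereas $\chi$ has one sign. So $\chi$ vanishes on an interval. Cutting the period inside this interval, we may extend $\chi$ antiperiodically. It follows that $\mu_1\le0$. Equality would make this extension a solution of (3.1), which is impossible because it vanishes on an interval.

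(ii) Put $\phi(\tau)=(\pi/\Theta)\int_0^\tau q\sqrt Q$. Then $\cos\phi$ and $\sin\phi$ are antiperiodic, and
$$\mathfrak q_0[\cos\phi]+\mathfrak q_0[\sin\phi]=\Big(\frac{\pi^2}{\Theta^2}-1\Big)\int_0^TQ\,d\tau<0.\qquad∎$$

### 3.3. The bed

**Lemma 3.3** (Open Gap). *Assume (M). There is no $\sigma>\sigma_*(0)$ with $\mu_1(0,\sigma)=\mu_2(0,\sigma)=0$.*

*Proof.* Suppose there is. Put $a=q^{-2}+\sigma>0$ and $J=aQ$. On the bed, $J=c_0(q^{-3}+\sigma q^{-1})$ for a constant $c_0>0$, so
$$\dot J=-c_0q^{-2}(3q^{-2}+\sigma)\,\dot q .$$
Thus $\dot J$ and $\dot q$ have opposite signs.

Let $\tau_1,\tau_2$ correspond to the points $x_1,x_2$ in (M), and let $w_j$ be a nontrivial solution of (3.1) vanishing at $\tau_j$. Both solutions are antiperiodic, and each has one simple zero per period. Hence $\dot Jw_1w_2$ has one sign and is not identically zero. But (3.1) gives
$$\frac d{d\tau}\big(a^2\dot w_1\dot w_2+Jw_1w_2\big)=\dot Jw_1w_2 ,$$
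and the quantity being differentiated is $T$-periodic. Integrating over a period gives a contradiction. ∎

### 3.4. Proof of hyperbolicity

*Proof of Theorem 3.1.* In case (b), Lemma 3.2(ii) gives $\mu_1(0,0)<0$, because $q\sqrt Q=N$ on the bed. So $\mu_1(0,\sigma)=0$ for some $\sigma>0$. Lemma 3.3 and (3.2) finish the proof.

Now assume (a), and suppose that (3.1) is never hyperbolic for $\sigma\ge0$.

*Step 1. For each $\psi\in[0,\pi]$ there is a unique $\sigma_1(\psi)>\sigma_*(\psi)$ at which $\mu_1=0$, and $\sigma_1$ is continuous.*

We must have $\int_0^TQ\,d\tau\ge0$. Otherwise Poincaré's inequality would make $\mathfrak q_\sigma$ positive definite on periodic functions for large $\sigma$.

Since $Q\not\equiv0$, there is a smooth periodic $\phi$ with $\mathfrak q_{\sigma_*}[\phi]<0$. Indeed, take $\phi=1$ if $\int Q>0$, and take $\phi=1+\epsilon Q$ with $\epsilon>0$ small if $\int Q=0$.

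Let $q$ attain its maximum at $\tau_0$, so that $0\le q^{-2}+\sigma_*\le C(\tau-\tau_0)^2$. Multiplying $\phi$ by
$$\min\{1,\ \eta^{-1}\operatorname{dist}(\tau,\tau_0+T\mathbb Z)\}$$
then changes $\mathfrak q_{\sigma_*}[\phi]$ by only $O(\eta)$. The product vanishes at $\tau_0$, so its restriction to $[\tau_0,\tau_0+T]$ extends antiperiodically. Thus $\mu_1<0$ for $\sigma$ close to $\sigma_*$. The claim follows from the continuity and strict monotonicity of $\mu_1$.

*Step 2. The relatively closed set*
$$E=\{\psi\in(0,\pi):\ \mu_2(\psi,\sigma_1(\psi))=0\}$$
*contains an interval.*

By Lemma 3.2(i), $\sigma_1>0$ on some interval. By (3.2), this interval lies in $E$.

*Step 3. Every accumulation point $\psi_1\in(0,\pi)$ of $E$ is interior to $E$.*

The matrix $M$ is analytic in $(\psi,\sigma)$, and it equals $-I$ at $(\psi_1,\sigma_1(\psi_1))$. Let $w$ solve (3.1) with $w(0)=0$ and $Y(0)=1$, where $Y=(q^{-2}+\sigma)\dot w$. Then $M_{12}=w(T)$, and
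$$\frac d{d\tau}\big(w\,\partial_\sigma Y-Y\partial_\sigma w\big)=\dot w^2 .$$
At the point in question $w(T)=0$ and $Y(T)=-1$, so $\partial_\sigma M_{12}=\int_0^T\dot w^2\,d\tau>0$.

Near this point, the zero set of $M_{12}$ is therefore the graph of an analytic function $\tilde\sigma(\psi)$. This function agrees with $\sigma_1$ on $E$. The analytic matrix $M(\psi,\tilde\sigma(\psi))+I$ vanishes on a set accumulating at $\psi_1$, so it vanishes near $\psi_1$. Thus zero is a double eigenvalue along the graph. Since $\mu_3>0$ there by continuity, $\mu_1=\mu_2=0$. This proves the claim.

Steps 2 and 3 give $E=(0,\pi)$. Letting $\psi\to0$ yields $\mu_1=\mu_2=0$ at $(0,\sigma_1(0))$, which contradicts Lemma 3.3. ∎

## 4. Growing Modes

Let $e^{T\gamma(\psi,\xi)}$ be the spectral radius of $M(\psi,\xi^2)$, and put $\gamma_*=\sup\gamma$. The function $\gamma\ge0$ is continuous, and it is positive exactly where (3.1) is hyperbolic.

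**Theorem 4.1** (Growing Modes). *Suppose $\gamma_*>0$. If $S$ is free, suppose also that $b>0$. Then conclusion (i) of Theorem 1.1 holds.*

We write $\|\cdot\|_j$ for Schatten norms and use the regularized determinant $\det_3(I+X)$; see [21, Chap. 9]. It is holomorphic in $X$, vanishes exactly when $I+X$ is not invertible, and satisfies
$$|{\det}_3(I+X)|\le e^{C\|X\|_3^3},\qquad \log{\det}_3(I+X)=\sum_{j\ge3}\frac{(-1)^{j+1}}j\operatorname{tr}X^j\quad\text{if }\|X\|<1. \tag{4.1}$$
For $X$ of trace class it equals $\det(I+X)\exp(-\operatorname{tr}X+\frac12\operatorname{tr}X^2)$.

In this section $l\ge1$. Constants are independent of $l$ and locally uniform in $\operatorname{Re}\lambda>0$.

### 4.1. The short-wave limit

We use the orthonormal basis $e_{nm}=\pi^{-1}e^{in\theta}\sin m\psi$, $n\in\mathbb Z$. Here $m=1,2,\dots$ in a channel, and $m=\frac12,\frac32,\dots$ if $S$ is free. For $R\ge1$, let $E_R$ be the projection onto the span of those $e_{nm}$ with $|n|\le R$ and $m\le Rl$.

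**Lemma 4.2** (Schatten Bounds). *We have $\|K_l\|_3^3\le Cl$ and*
$$\|B(I-E_R)\Gamma\mathbb P_l\|_3^3+\|\mathbb P_l\Gamma^*(I-E_R)A\|_3^3\le Cl/R .$$

*Proof.* Let $v\in\mathcal H_l$, and let $f_{nm}$ be the coefficients of $\Gamma v$. The field $v$ is orthogonal to $\rho^{-1}\nabla_l(e^{in\theta}\cos m\psi)$. This weak form of (2.5) and Bessel's inequality give
$$\sum_{n,m}\Big(1+\frac{m^2}{n^2+l^2}\Big)|f_{nm}|^2\le C\|v\|^2 .$$
Hence $\langle\partial_\theta\rangle^{-1}\Gamma\mathbb P_l=\Lambda_lC_l$, where $C_l$ is uniformly bounded and $\Lambda_l$ is diagonal with entries
$$(1+n^2)^{-1/2}\Big(1+\frac{m^2}{n^2+l^2}\Big)^{-1/2}.$$
Summing first in $m$ gives
$$\|\Lambda_l\|_3^3\le C\sum_n(1+n^2)^{-3/2}(|n|+l)\le Cl,$$
and in the same way $\|(I-E_R)\Lambda_l\|_3^3\le Cl/R$. Since $B\langle\partial_\theta\rangle$ and $A^*\langle\partial_\theta\rangle$ are bounded, the lemma follows. ∎

For $\xi\in\mathbb R$, put $k=\xi\nabla\psi+e_z$. Let $\mathbb P^\xi$ be the pointwise orthogonal projection onto $k^\perp$. The operator $\mathbb P^\xi Z\mathbb P^\xi$ acts on each streamline separately, and we denote its restriction to the streamline $\psi$ by $K^{\psi,\xi}(\lambda)$.

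On one streamline, $A$ and $B$ are Hilbert–Schmidt. Also $\xi\,v\cdot\nabla\psi=-v_3$ when $v\perp k$. Therefore
$$\|K^{\psi,\xi}\|_2\le C(1+|\xi|)^{-1}. \tag{4.2}$$

**Lemma 4.3** (Traces). *For every $j\ge3$,*
$$\lim_{l\to\infty}\frac1l\operatorname{tr}K_l^j=\frac1{2\pi}\int_{\mathbb R}\int_0^\pi\operatorname{tr}(K^{\psi,\xi})^j\,d\psi\,d\xi .$$

*Proof.* We first claim that if $l\to\infty$ and $m/l\to\xi\in\mathbb R$, then
$$e^{-im\psi}\,\mathbb P_l\,e^{im\psi}\to\mathbb P^\xi\quad\text{strongly on }\mathcal H. \tag{4.3}$$
It suffices to test this on fields $fk$ and $k\times a$, with $f$ and $a$ smooth and compactly supported in $\mathcal O$. In $\mathcal H$ we have
$$(il\rho)^{-1}\nabla_l(\rho fe^{im\psi})=e^{im\psi}fk+o(1),\qquad (il)^{-1}\nabla_l\times(ae^{im\psi})=e^{im\psi}k\times a+o(1).$$
The first left-hand side lies in $\mathcal H_l^\perp$ and the second in $\mathcal H_l$. This proves (4.3).

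Now write $K_l^j=K_l^{j-1}(B\Gamma+\Gamma^*A)\mathbb P_l$. Insert $E_R$ between $B$ and $\Gamma$, and between $\Gamma^*$ and $A$. Lemma 4.2, Hölder's inequality and cyclicity of the trace give
$$\operatorname{tr}K_l^j=\operatorname{tr}(E_RW_l)+O(lR^{-1/3}),\qquad W_l=\Gamma K_l^{j-1}B+AK_l^{j-1}\Gamma^* .$$
Define $W^{\psi,\xi}$ by the same formula with $K^{\psi,\xi}$ in place of $K_l$. Its trace is $\operatorname{tr}(K^{\psi,\xi})^j$, and by (4.2) its trace norm is $O((1+|\xi|)^{-2})$.

The operators $A$, $B$, $\Gamma$ and $\Gamma^*$ commute with multiplication by $e^{im\psi}$. So if $m/l\to\xi>0$, then (4.3) gives
$$\langle W_le_{nm},e_{nm}\rangle\to\frac1{4\pi^2}\sum_\pm\int_0^\pi\big\langle W^{\psi,\pm\xi}e^{in\theta},e^{in\theta}\big\rangle_{L^2(d\theta)}\,d\psi .$$
The cross terms disappear by the Riemann–Lebesgue lemma. Sum over $|n|\le R$ and $m\le Rl$, divide by $l$, and apply dominated convergence. Then let $R\to\infty$. ∎

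**Lemma 4.4** (Limiting Spectrum). *Let $\operatorname{Re}\lambda>0$ and $|\operatorname{Im}\lambda|<\min\Omega$. Then $I+K^{\psi,\xi}(\lambda)$ fails to be invertible if and only if $\lambda=\gamma(\psi,\xi)$. In particular $\gamma_*\le\lambda_1$.*

*Proof.* A field $v$ lies in the kernel exactly when $v\perp k$ and $v+Zv$ is parallel to $k$. Since $\mathcal M(fk)=(\mathcal Df)k$, (2.4) shows that this means $v\perp k$ and $F=fk$ for some scalar $f$.

We apply Lemma 2.1. As $k\cdot U=0$, we get $e=0$. Next, $v_3=-\xi\mathcal Dw$, so $f=-\xi\mathcal D^2w$. The remaining equation is
$$\mathcal D\big((q^{-2}+\xi^2)\mathcal Dw\big)+Qw=0 .$$
Conversely, a $2T$-periodic solution $w$ determines an element of the kernel through $v\cdot\nabla\psi=\mathcal Dw$, $v\cdot U=-\omega w$ and $v_3=-\xi\mathcal Dw$.

The displayed equation says that $e^{\lambda\tau}w$ solves (3.1). So the kernel is nontrivial exactly when $e^{2\lambda T}$ is an eigenvalue of $M^2$. Since $M$ is real with determinant one, an eigenvalue of $M^2$ outside the unit circle must equal $e^{2\gamma T}$. Hence $\lambda\in\gamma+i\Omega\mathbb Z$. ∎

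### 4.2. Zeros of the determinant

Define
$$\Phi(\lambda)=\frac1{2\pi}\int_{\mathbb R}\int_0^\pi\log\big|{\det}_3(I+K^{\psi,\xi}(\lambda))\big|\,d\psi\,d\xi .$$
For $0<\varepsilon<\min\{\gamma_*,\min\Omega\}$, let
$$\mathcal U=\{\lambda:\ \operatorname{Re}\lambda>\gamma_*-\varepsilon,\ |\operatorname{Im}\lambda|<\varepsilon\}.$$

**Lemma 4.5** (Zeros). *Let $d_l$ be holomorphic on $\mathcal U$. Suppose that $l^{-1}\log|d_l|$ is bounded above locally uniformly, and converges pointwise to $\Phi$ for $\operatorname{Re}\lambda$ sufficiently large. Then $d_l$ has a zero in $\mathcal U$ for all large $l$.*

*Proof.* By (4.1) and (4.2), the integrand defining $\Phi$ is bounded above, and it is $O(|\xi|^{-3})$ for large $|\xi|$. So $\Phi$ is subharmonic. By Lemma 4.4, it is harmonic on the slit domain
$$\mathcal U'=\mathcal U\setminus(\gamma_*-\varepsilon,\gamma_*],$$
which is connected.

By Fubini's theorem and Lemma 4.4, the measure $\Delta\Phi$ dominates on $\mathcal U$ the image of $d\psi\,d\xi$ under $\gamma$. The set $\{\gamma>\gamma_*-\varepsilon\}$ is open and nonempty, so $\Delta\Phi\neq0$ on $\mathcal U$.

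Suppose that $d_l$ has no zero in $\mathcal U$ along some sequence $l\to\infty$. The functions $l^{-1}\log|d_l|$ are then harmonic. By Harnack's inequality, a subsequence converges locally uniformly to a harmonic function $H$ on $\mathcal U$. We have $H=\Phi$ for large $\operatorname{Re}\lambda$, and hence on all of $\mathcal U'$. The slit has zero area, so $\Delta\Phi=\Delta H=0$ in the sense of distributions. This is a contradiction. ∎

*Proof of Theorem 4.1 for a channel.* Take $d_l=\det_3(I+K_l)$. Lemma 4.2 and (4.1) give $\log|d_l|\le Cl$.

For $\operatorname{Re}\lambda\ge\lambda_1$ we have $\|K_l\|\le\frac12$, and so $|\operatorname{tr}K_l^j|\le C2^{-j}l$. We may therefore pass to the limit term by term in (4.1). Lemma 4.3 gives $l^{-1}\log|d_l|\to\Phi$. Now apply Lemmas 4.5 and 2.2. ∎

### 4.3. The free surface

The free surface adds a term that is large in norm. Up to a small error, however, its rank is $o(l/\log l)$, so it does not affect the limit $\Phi$.

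*Proof of Theorem 4.1 for a free surface.* Let $\Gamma_Sv$ be the trace of $\Gamma\mathbb P_lv$ on $S$, defined by Green's formula
$$\int\varphi\,\overline{\Gamma_Sv}\,d\theta=\langle\rho^{-1}\nabla_l\varphi,\mathbb P_lv\rangle,\qquad\varphi\in H^1(\mathcal O).$$
Testing with sums of the functions $e^{in\theta}e^{-(|n|+l)(\pi-\psi)}$ gives
$$\sum_n\frac{|(\Gamma_Sv)_n|^2}{|n|+l}\le C\|v\|^2. \tag{4.4}$$

By (2.4), a growing mode satisfies $\rho(v+Zv)=-\nabla_l\varphi$ with $\varphi=\mathcal D^{-1}p$. Condition (1.4) becomes $\varphi|_S=Y\Gamma_Sv$, where $Y=\Omega\mathcal D^{-1}b\mathcal D^{-1}$. The eigenvalue problem is thus
$$(I+K_l+G)v=0,\qquad G=\Gamma_S^*Y\Gamma_S .$$
Since $Y$ gains two derivatives, $G$ maps $H^s\cap\mathcal H_l$ into $H^{s+1}$. As in Lemma 2.2, every nonzero solution is smooth and gives a growing mode.

*Splitting of $G$.* Let $E'$ be the projection onto the Fourier modes $|n|>l^{2/3}$ on $S$. Put
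$$G_2=\Gamma_S^*E'YE'\Gamma_S,\qquad G_1=G-G_2,\qquad\tilde K=K_l+G_2 .$$
The operator $\langle\partial_\theta\rangle Y\langle\partial_\theta\rangle$ is bounded, so (4.4) gives
$$\|G_1\|\le Cl,\qquad\operatorname{rank}G_1\le R_l=O(l^{2/3}),\qquad\|G_2\|_3^3\le C\sum_{|n|>l^{2/3}}\frac{(|n|+l)^3}{n^6}\to0 .$$
Define the holomorphic function
$$D(\lambda,s)={\det}_3(I+\tilde K+sG_1)\exp\Big(s\operatorname{tr}G_1-s\operatorname{tr}\tilde KG_1-\tfrac12s^2\operatorname{tr}G_1^2\Big),$$
and let $d_l=D(\cdot,1)$. The zeros of $d_l$ give growing modes. Wherever $I+\tilde K$ is invertible,
$$D(\lambda,s)={\det}_3(I+\tilde K)\,\det\big(I+s(I+\tilde K)^{-1}G_1\big). \tag{4.5}$$
Hence $D$ is a polynomial in $s$ of degree at most $R_l$.

*Upper bound.* On the circle $|s|=1/l$ we have $\|sG_1\|\le C$, so (4.1) gives $|D|\le e^{Cl}$. The maximum principle for $s^{-R_l}D$ outside this circle yields
$$|d_l|\le l^{R_l}e^{Cl}\le e^{C'l}.$$

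*The limit for large $\operatorname{Re}\lambda$.* Since $\|G_2\|_3\to0$, the channel argument shows that $l^{-1}\log|\det_3(I+\tilde K)|\to\Phi$. It remains to show that the logarithm of the modulus of the second factor in (4.5), at $s=1$, is $o(l)$.

That factor has modulus at most $(Cl)^{R_l}$. Its reciprocal is $\det(I-(I+K_l+G)^{-1}G_1)$. It therefore suffices to prove that $I+K_l+G$ is invertible and that
$$\|(I+K_l+G)^{-1}G_1\|\le Cl^{C}. \tag{4.6}$$

Suppose $(I+K_l+G)v=G_1v_0$. We have $G_1v_0=\Gamma_S^*\varphi_0$, where
$$\varphi_0=\big((I-E')Y+E'Y(I-E')\big)\Gamma_Sv_0$$
is smooth and satisfies $\|\varphi_0\|_{H^2}\le Cl^C\|v_0\|$. So $v$ is smooth and solves (2.3), with $p=bw-\mathcal D\varphi_0$ on $S$.

Multiply (2.3) by $\rho\bar v$, integrate, and take real parts. Using $\|w\|_{L^2(\mathcal O)}\le C\|v\|/\operatorname{Re}\lambda$ and (4.4), we find
$$(\operatorname{Re}\lambda-C_0)\|v\|^2+\int_S\big(b\operatorname{Re}\lambda-\tfrac12\dot b\big)|w|^2\,d\tau\le Cl^C\|v_0\|\,\|v\| ,$$
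where $C_0$ is independent of $l$ and of $\operatorname{Re}\lambda\ge1$. Since $b>0$, the boundary integral is nonnegative for large $\operatorname{Re}\lambda$. Taking $v_0=0$ gives injectivity, and hence invertibility by the Fredholm alternative. General $v_0$ gives (4.6).

Lemma 4.5 now applies. ∎

## 5. Nonlinear Instability

In this section the fluid lies in a channel.

**Theorem 5.1** (Nonlinear Instability). *Any growing mode with $l\neq0$ gives rise to solutions as in Theorem 1.1(ii).*

The mode need not be the fastest growing one. The next lemma takes the place of that assumption in Grenier's scheme.

**Lemma 5.2** (Forced Problem). *Let $\operatorname{Re}\lambda_0>0$, $l_0\in\mathbb R$, and let $j\ge0$ be an integer. Add to the first two equations of (1.3) a forcing $t^je^{\lambda_0t+il_0z}(f_1,f_2)$, with $f_1,f_2$ smooth on $\overline{\mathcal O}$. Then there is a solution equal to $e^{\lambda_0t+il_0z}$ times a polynomial in $t$ with smooth coefficients.*

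*Proof.* For the forcing $e^{\lambda t+il_0z}(f_1,f_2)$, the density equation gives $r=\mathcal D^{-1}f_2-\rho'w$. The problem then reduces, as in §2, to
$$(I+K_{l_0}(\lambda))v=\mathbb P_{l_0}\rho^{-1}\mathcal M^{-1}\big(f_1+\rho^{-1}(\mathcal D^{-1}f_2)\nabla P\big).$$
By Lemma 2.2, $K_{l_0}$ is a holomorphic family of compact operators on each $H^s\cap\mathcal H_{l_0}$. Moreover, $I+K_{l_0}$ is injective for $\operatorname{Re}\lambda\ge\lambda_1$. By the analytic Fredholm theorem, the solution $X(\lambda)=(v,r,p)$ is meromorphic in $\operatorname{Re}\lambda>0$, with values in every $H^s$. The required solution is
$$j!\operatorname*{Res}_{\lambda=\lambda_0}\frac{e^{\lambda t+il_0z}X(\lambda)}{(\lambda-\lambda_0)^{j+1}}.\qquad∎$$

*Proof of Theorem 5.1.* Put $\alpha=\operatorname{Re}\lambda$, and let $X_1=(v^{(1)},r^{(1)},p^{(1)})$ be the real part of the mode. Let $\mathcal E_j$ be the space of finite sums of terms
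$$e^{(j_1\lambda+j_2\bar\lambda)t+i(j_1-j_2)lz}\times(\text{a polynomial in }t\text{ with smooth coefficients}),\qquad j_1,j_2\ge0,\quad j_1+j_2=j .$$
Differentiation preserves $\mathcal E_j$, and $\mathcal E_j\mathcal E_{j'}\subset\mathcal E_{j+j'}$. Equations (1.1) are polynomial in the unknowns and their derivatives. Lemma 5.2 therefore lets us choose real $X_j\in\mathcal E_j$ successively so that
$$(\mathbf u^a,\varrho^a,\mathcal P^a)=(U,\rho,P)+X_1+\dots+X_n$$
solves (1.1) up to errors $F_1,F_2$ in $\sum_{j>n}\mathcal E_j$. The divergence and boundary conditions hold exactly. For $t\le0$,
$$\|(F_1,F_2)\|_{H^3}\le C_ne^{n\alpha t},\qquad\|X_2+\dots+X_n\|_{H^s}\le C_{n,s}e^{3\alpha t/2}.$$

Fix $\varepsilon_1>0$ so small that a function of $H^3$ norm at most $2\varepsilon_1$ is bounded by $\frac12\min\rho$. Choose $t_0<0$, depending on $n$, so that $\|X_1+\dots+X_n\|_{H^4}\le\varepsilon_1$ for $t\le t_0$.

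Given $t_1<t_0$, let $(\mathbf u,\varrho,\mathcal P)$ solve (1.1) with $(\mathbf u,\varrho)=(\mathbf u^a,\varrho^a)$ at time $t_1$. By the standard local theory (cf. [3]), this solution exists and is smooth as long as $(\mathbf u,\varrho)$ is bounded in $H^3$ and $\varrho$ is bounded away from zero. Its difference $(\tilde{\mathbf u},\tilde\varrho,\tilde{\mathcal P})$ from the approximate solution satisfies
$$\tilde{\mathbf u}_t+\mathbf u\cdot\nabla\tilde{\mathbf u}=-\tilde{\mathbf u}\cdot\nabla\mathbf u^a-\frac{\nabla\tilde{\mathcal P}}\varrho+\frac{\tilde\varrho\,\nabla\mathcal P^a}{\varrho\varrho^a}-\frac{F_1}{\varrho^a},\qquad\tilde\varrho_t+\mathbf u\cdot\nabla\tilde\varrho=-\tilde{\mathbf u}\cdot\nabla\varrho^a-F_2 .$$

Let $\mathsf E=\|(\tilde{\mathbf u},\tilde\varrho)\|_{H^3}$, and suppose $\mathsf E\le\varepsilon_1$. Taking the divergence and the normal trace of the first equation gives a Neumann problem for $\tilde{\mathcal P}$. No derivative is lost, because $\nabla\cdot(\mathbf u\cdot\nabla\tilde{\mathbf u})=\sum\partial_iu_j\,\partial_j\tilde u_i$, and $\mathbf u\cdot\nabla\tilde u_2=0$ on the flat walls. Hence
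$$\|\nabla\tilde{\mathcal P}\|_{H^3}\le C(\mathsf E+\|F_1\|_{H^3}).$$
The $H^3$ estimate for transport equations then yields
$$\frac{d\mathsf E}{dt}\le C_1\big(\mathsf E+C_ne^{n\alpha t}\big),$$
with $C_1$ independent of $n$.

Fix $n\ge2$ with $n\alpha>C_1$. Gronwall's inequality gives $\mathsf E\le C'e^{n\alpha t}$, with $C'$ independent of $t_1$. Decrease $t_0$ so that $C'e^{n\alpha t_0}<\varepsilon_1$. The solution then exists and obeys this bound on all of $[t_1,t_0]$.

Since $l\ne0$, the field $v^{(1)}$ has zero mean in $z$, and its $L^2$ norm is $c_1e^{\alpha t}$ for some $c_1>0$. For every $V$ independent of $z$,
$$\|\mathbf u(t_0)-V\|_{L^2}\ge c_1e^{\alpha t_0}-Ce^{3\alpha t_0/2}.$$
After a final decrease of $t_0$, the right side is at least $\varepsilon_0:=\frac12c_1e^{\alpha t_0}$, which does not depend on $t_1$. Put $\delta=e^{\alpha t_1}$ and $T_\delta=t_0-t_1$, and translate time by $t_1$. The initial perturbation is $O(\delta)$ in every $H^s$. ∎

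## 6. Main Result

*Proof of Theorems 1.1 and 1.2.* Under the hypotheses of Theorem 1.2, Theorem 3.1 gives $\gamma_*>0$. Theorem 4.1 then gives conclusion (i). In a channel, Theorem 5.1 gives conclusion (ii). Every wave in a channel is internal, so Theorem 1.1 is case (a) of Theorem 1.2. ∎

*Remark.* In the proof of Theorem 3.1(a), the assumption that the wave is internal serves only to make $\mu_1(\psi,0)$ negative somewhere. By Lemma 3.2(ii), an analytic surface wave with (M) and $b>0$ therefore also has growing modes if $Q>0$ and $\int_0^Tq\sqrt Q\,d\tau>\pi$ on any one streamline. At small amplitude, this holds when the frequency seen by the particles is less than $2N$ at some depth.

Faster surface waves are outside the scope of the argument. We have also not proved nonlinear instability with a free surface, or instability to purely two-dimensional perturbations.

## References

[1] T. R. Akylas and C. Kakoutas, *Stability of internal gravity wave modes: from triad resonance to broadband instability*, J. Fluid Mech., 961 (2023), A22.

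[2] C. J. Amick, *Semilinear elliptic eigenvalue problems on an infinite strip with an application to stratified fluids*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 11 (1984), pp. 441–499.

[3] H. Beirão da Veiga and A. Valli, *On the Euler equations for nonhomogeneous fluids (II)*, J. Math. Anal. Appl., 73 (1980), pp. 338–350.

[4] B. J. Bayly, *Three-dimensional centrifugal-type instabilities in inviscid two-dimensional flows*, Phys. Fluids, 31 (1988), pp. 56–64.

[5] R. Bianchini, L. Franzoi and A. Maspero, *Nonlinear instability of internal waves in the two-dimensional Boussinesq equations*, arXiv:2612.05988 (2026).

[6] R. Bianchini, A. Maspero and S. Pasquali, *Instabilities of internal gravity waves in the two-dimensional Boussinesq system*, preprint (2025).

[7] J. L. Bona, D. K. Bose and R. E. L. Turner, *Finite-amplitude steady waves in stratified fluids*, J. Math. Pures Appl., 62 (1983), pp. 389–439.

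[8] E. A. Coddington and N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, New York, 1955.

[9] R. E. Davis and A. Acrivos, *The stability of oscillatory internal waves*, J. Fluid Mech., 30 (1967), pp. 723–736.

[10] P. G. Drazin, *On the instability of an internal gravity wave*, Proc. Roy. Soc. London A, 356 (1977), pp. 411–432.

[11] M.-L. Dubreil-Jacotin, *Sur les théorèmes d'existence relatifs aux ondes permanentes périodiques à deux dimensions dans les liquides hétérogènes*, J. Math. Pures Appl. (9), 16 (1937), pp. 43–67.

[12] S. Friedlander and M. M. Vishik, *Instability criteria for the flow of an inviscid incompressible fluid*, Phys. Rev. Lett., 66 (1991), pp. 2204–2206.

[13] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math., 53 (2000), pp. 1067–1091.

[14] K. Hasselmann, *A criterion for nonlinear wave stability*, J. Fluid Mech., 30 (1967), pp. 737–739.

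[15] S. Leblanc, *Local stability of Gerstner's waves*, J. Fluid Mech., 506 (2004), pp. 245–254.

[16] A. Lifschitz and E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A, 3 (1991), pp. 2644–2651.

[17] R. P. Mied, *The occurrence of parametric instabilities in finite-amplitude internal gravity waves*, J. Fluid Mech., 78 (1976), pp. 763–784.

[18] V. Ovsienko and S. Tabachnikov, *Sturm theory, Ghys theorem on zeroes of the Schwarzian derivative and flattening of Legendrian curves*, Selecta Math., 2 (1996), pp. 297–307.

[19] C. Puntini, *Instability of exact finite-amplitude acoustic-gravity waves*, arXiv:2610.35210 (2026).

[20] R. E. L. Turner, *Internal waves in fluids with rapidly varying density*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 8 (1981), pp. 513–573.

[21] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., American Mathematical Society, Providence, RI, 2005.

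[22] S. Walsh, *Stratified steady periodic water waves*, SIAM J. Math. Anal., 41 (2009), pp. 1054–1105.

[23] H. Widom, *Eigenvalue distribution of nonselfadjoint Toeplitz matrices and the asymptotics of Toeplitz determinants in the case of nonvanishing index*, Oper. Theory Adv. Appl., 48 (1990), pp. 387–421.
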